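# Global existence for the mass-supercritical nonlinear Schrödinger equation with white noise dispersion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear Schrödinger equation with white noise dispersion on $\mathbb R^d$, $d\le 3$. Treating it as a stochastic Hamiltonian flow whose nonlinear part leaves the density fixed, we prove that every $H^1$ solution is almost surely global for the nonlinearities $\pm|u|^{2\sigma}u$ with $0<\sigma\le 3/d$. This goes beyond the mass-critical exponent $2/d$. In particular, an arbitrarily weak white noise in the dispersion prevents blow-up for the focusing cubic equation in three dimensions.

## 1. Introduction

The nonlinear Schrödinger equation (NLSE)
$$
i\partial_tu+\Delta u+\kappa|u|^{2\sigma}u=0,\qquad x\in\mathbb R^d,
$$
is a basic model for wave packets in optics, plasmas and condensates. In the focusing case $\kappa>0$, it has solutions that blow up in finite time once $\sigma$ reaches the mass-critical exponent $2/d$ [15]. If the dispersion fluctuates randomly on a short scale, as in optical fibers with random dispersion management, a diffusion limit [11, 16] leads to the NLSE with white noise dispersion
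$$
i\,du+\Delta u\circ dB_t+f(|u|^2)u\,dt=0,\qquad u(0)=u_0,\qquad B_t=\gamma t+\varepsilon W_t. \tag{1.1}
$$
Here $W$ is a standard real Brownian motion on a filtered probability space $(\Omega,\mathcal F,\{\mathcal F_t\},\mathbb P)$ satisfying the usual conditions, and $\circ$ denotes the Stratonovich product. The mean dispersion is $\gamma\in\mathbb R$ and the noise strength is $\varepsilon\neq0$.

Throughout, $d\in\{1,2,3\}$, the datum $u_0\in H^1(\mathbb R^d)$ is deterministic, and $f\in C^1((0,\infty);\mathbb R)$ satisfies
$$
|f(\rho)|+\rho|f'(\rho)|\le C_f\,(1+\rho^{3/d}). \tag{1.2}
$$
This covers $f(\rho)=\kappa\rho^\sigma$ for all $\kappa\in\mathbb R$ and $0<\sigma\le3/d$. Put $U(s)=e^{is\Delta}$ and $N(z)=f(|z|^2)z$, with $N(0)=0$. A solution of (1.1) is a continuous $H^1$-valued path such that
$$
u(t)=U(B_t)u_0+i\int_0^tU(B_t-B_{t'})N(u(t'))\,dt'. \tag{1.3}
$$

We are interested in whether this noise prevents blow-up. De Bouard and Debussche [11] proved global existence for $\sigma<2/d$. Debussche and Tsutsumi [12] reached the critical exponent $\sigma=2$ in dimension one, and Duboscq and Réveillac [13] treated the mass-critical equation in general dimension. Pathwise theories for rough modulations were developed in [4, 20]. The global results in these works come from iterating a local theory in $L^2$, which ends at $\sigma=2/d$. Above that exponent the mass no longer controls the solution, and (1.1) has no conserved energy.

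On the basis of scaling and one-dimensional simulations, Belaouar, de Bouard and Debussche [2] conjectured that the noise moves the critical exponent to $4/d$. To our knowledge, global existence for large data has remained open for every $\sigma>2/d$, including the cubic equation in $\mathbb R^3$. Noise in the potential behaves differently. A conservative one can provoke blow-up [10], while a strong non-conservative one prevents it with high probability [1].

We prove that under (1.2), for every $u_0\in H^1$, every $\gamma$ and every $\varepsilon\ne0$, the solution of (1.1) is almost surely global and its $H^1$ norm has finite moments of all orders (Theorem 5.1). The endpoint $\sigma=3/d$ is included. This settles the problem for the cubic equation in dimension three and the septic equation in dimension one. The part $3/d<\sigma<4/d$ of the conjecture is not decided here.

A related structure appears in Cui, Liu and Zhou [8] (see also [9]). They write the analogue of (1.1) on a finite graph, in Madelung variables, as a stochastic Wasserstein Hamiltonian flow. The kinetic energy and the Fisher information drive the noise, and a functional of the density alone drives the drift. Global existence on the graph then follows from an energy estimate based on Poisson brackets. That estimate fails on $\mathbb R^d$, where our proof uses two related facts:

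- Functionals of the density are unaffected by the nonlinearity. This gives an interaction Morawetz estimate that holds in the focusing case too.
- The Poisson bracket in the energy identity is a derivative along the noise, so a corrector removes it.

The deterministic interaction Morawetz identity is due to [7], and to [6, 18] in low dimensions. Correctors are a classical tool in stochastic averaging [17] and in regularization by noise [14].

Section 2 explains the exponent $3/d$ by a formal argument. Section 3 contains the local theory and the Itô calculus, and Section 4 the a priori estimates. In Section 5 we prove global existence and apply it to rapidly fluctuating dispersion.

## 2. Why does the noise act beyond the mass-critical exponent?

This section is formal and is not used in the proofs. Take $B=W$ and $f(\rho)=\kappa\rho^\sigma$. The substitution $u=\sqrt\rho\,e^{iS}$ turns (1.1) into the continuum version of the flow in [8],
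$$
d\rho=\frac{\delta\mathcal H_1}{\delta S}\circ dW_t,\qquad
dS=-\frac{\delta\mathcal H_0}{\delta\rho}\,dt-\frac{\delta\mathcal H_1}{\delta\rho}\circ dW_t, \tag{2.1}
$$
where
$$
\mathcal H_0=-\frac{\kappa}{\sigma+1}\int\rho^{\sigma+1}dx,\qquad
\mathcal H_1=\int\Big(\rho|\nabla S|^2+\frac{|\nabla\rho|^2}{4\rho}\Big)dx=\|\nabla u\|_{L^2}^2 .
$$

The noise conserves $\mathcal H_1$, which therefore changes only through its Poisson bracket with $\mathcal H_0$. Suppose that the mass is of order one and $\mathcal H_1=\Lambda^2$ is large. The bracket can be of size $\Lambda^{d\sigma+2}$, far too large for Gronwall's inequality. However, up to sign it is the derivative of $\mathcal H_0$ along the free flow, and a corrector of size $\Lambda^{d\sigma-2}$ removes it. What remains is a drift of size $\Lambda^{2d\sigma-2}$ and a martingale whose quadratic variation grows at the rate $\Lambda^{2d\sigma}$. Both reach these sizes only while the solution is concentrated at the scale $1/\Lambda$.

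The density equation in (2.1) contains no $\mathcal H_0$, so the nonlinearity cannot hold the density together. During a time $T$, concentration should then last no longer than $\Lambda^{-2}\sqrt T$, the time a Brownian path spends in a window of width $\Lambda^{-2}$. The relative drift and the relative variance of $\mathcal H_1$ are thus both of order
$$
\Lambda^{2d\sigma-6}\sqrt T .
$$
For $\sigma\le 3/d$, doubling $\Lambda$ takes a time that does not shrink as $\Lambda\to\infty$, and this rules out blow-up.

## 3. Nonlinear Schrödinger equation with white noise dispersion

Set
$$
r=2+\frac6d,\qquad q=\frac{2r}3 .
$$
Thus $r=8,5,4$ for $d=1,2,3$, and $q>2$. We write $r',q'$ for the conjugate exponents, $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^d)$, and $(\varphi,h)=\operatorname{Re}\int\varphi\bar h\,dx$. Unless stated otherwise, constants depend only on $d$, $C_f$ and $\|u_0\|_2$.

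Since $d(\frac12-\frac1r)=\frac3r=\frac2q$, the dispersive, Strichartz and Gagliardo–Nirenberg inequalities [3] read
$$
\|U(s)\varphi\|_r\le C|s|^{-3/r}\|\varphi\|_{r'},\qquad
\|U(\cdot)\varphi\|_{L^q(\mathbb R;L^r)}\le C\|\varphi\|_2,\qquad
\|\varphi\|_r^r\le C\|\varphi\|_2^{r-3}\|\nabla\varphi\|_2^3. \tag{3.1}
$$

Fix a smooth function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $f_2=\chi f$, $f_1=f-f_2$, $N_j(z)=f_j(|z|^2)z$ and $F(\rho)=\int_0^\rho f_2$. By (1.2), $N_1$ is globally Lipschitz with $N_1(0)=0$, while $N_2$ is $C^1$ and
$$
|F(|z|^2)|\le C|z|^r,\qquad |N_2(z)|\le C|z|^{r-1},\qquad |DN_2(z)|\le C|z|^{r-2}. \tag{3.2}
$$
Because $H^1\subset L^{2r-2}$, each $N_j$ maps $H^1$ continuously into $L^2$ and is bounded on bounded sets.

The local theory is a variant of known arguments (see [3, 13, 20]). We include it to fix the statement.

**Proposition 3.1.** *Let $B$ be a continuous path with $B_0=0$. Assume that for each $T$ there is $\ell_T<\infty$ such that*
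$$
\int_0^Tg(B_t)\,dt\le\ell_T\int_{\mathbb R}g(s)\,ds\qquad\text{for all Borel } g\ge0. \tag{3.3}
$$
*Then (1.3) has a unique maximal solution $u\in C([0,\tau^*);H^1)$, and:*

*(i) $u\in L^q_{\rm loc}([0,\tau^*);W^{1,r})$;*

*(ii) $v=U(-B)u$ belongs to $C^1([0,\tau^*);L^2)$, with $\dot v=iU(-B)N(u)$, and $\|u(t)\|_2=\|u_0\|_2$;*

*(iii) if $\tau^*<\infty$, then $\|\nabla u(t)\|_2\to\infty$ as $t\uparrow\tau^*$.*

*Proof.* Let $J=[t_0,t_1]\subset[0,T]$ and $X=L^\infty(J;L^2)\cap L^q(J;L^r)$. By (3.1) and (3.3), the map $\varphi\mapsto U(B_\cdot)\varphi$ is bounded from $L^2$ to $X$.

The Christ–Kiselev lemma [5] says that an integral operator bounded from $L^{p_1}$ to $L^{p_2}$, with $p_1<p_2$, stays bounded when its kernel is restricted to $t'<t$. Together with duality and Minkowski's inequality, it gives
$$
\Big\|U(B_t)\varphi+\int_{t_0}^tU(B_t-B_{t'})(g_1+g_2)\,dt'\Big\|_X
\le C(\ell_T)\big(\|\varphi\|_2+\|g_1\|_{L^1L^2}+\|g_2\|_{L^{q'}L^{r'}}\big).
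$$
If $u$ and $\tilde u$ are bounded by $A$ in $L^\infty(J;H^1)$, then (3.2) and Hölder's inequality yield
$$
\|N_1(u)-N_1(\tilde u)\|_{L^1L^2}+\|N_2(u)-N_2(\tilde u)\|_{L^{q'}L^{r'}}
\le C\big(|J|+|J|^{1-2/q}A^{r-2}\big)\|u-\tilde u\|_X .
$$
The same bound holds for $\nabla N_1(u)$ and $\nabla N_2(u)$, with $\|\nabla u\|_X$ on the right.

Hence the Duhamel map is a contraction, for the distance of $X$, on the complete set $\{\|u\|_X+\|\nabla u\|_X\le A\}$. Here $A$ is a multiple of $\|u(t_0)\|_{H^1}$, and $|J|$ is small depending only on $A$ and $\ell_T$. The fixed point is continuous in $H^1$. The difference estimate also gives uniqueness in $C(J;H^1)\subset X$.

This proves existence, uniqueness, (i), and the blow-up of the $H^1$ norm at a finite $\tau^*$. Property (ii) follows from (1.3) and $(u,iN(u))=0$, and (iii) follows. ∎

Brownian local time is jointly continuous [19, Chapter VI], so $W$ satisfies (3.3) almost surely. By the Cameron–Martin theorem, so does $\gamma t+\varepsilon W_t$. On $[0,t]$ the solution is obtained by Picard iteration from the path on $[0,t]$. It is therefore adapted, and $\tau^*$ is a stopping time. Until the last step of the proof of Theorem 5.1, we take $B=W$.

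For a real functional $G$, denote its derivative along the noise by
$$
\mathcal DG(\varphi)=\frac d{ds}G(U(s)\varphi)\Big|_{s=0}.
$$
We call $G\in C^1(H^1;\mathbb R)$ *admissible* if the following hold:

- $G'(\varphi)h=(\mathsf G(\varphi),h)$ for a map $\mathsf G:H^1\to L^2$;
- $s\mapsto G(U(s)\varphi)$ is $C^2$ for every $\varphi\in H^1$;
- $\mathsf G$, $\mathcal DG$ and $\mathcal D^2G$ are continuous on $H^1$ and bounded on bounded sets.

**Lemma 3.2.** *If $G$ is admissible, then for $t<\tau^*$,*
$$
dG(u)=\mathcal DG(u)\,dW_t+\Big[\tfrac12\mathcal D^2G(u)+G'(u)\big(iN(u)\big)\Big]dt. \tag{3.4}
$$

*Proof.* For $\delta>0$ let $u^\delta=e^{\delta\Delta}u=U(W_t)v^\delta(t)$. By Proposition 3.1(ii), $v^\delta$ is an adapted $C^1$ path in $H^2$. The function $(s,\xi)\mapsto G(U(s)\xi)$ has two continuous derivatives in $s$ and one in $\xi$. The one-dimensional Itô formula, with $v^\delta$ as a finite-variation parameter, gives
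$$
dG(u^\delta)=\mathcal DG(u^\delta)\,dW_t+\Big[\tfrac12\mathcal D^2G(u^\delta)+G'(u^\delta)\big(ie^{\delta\Delta}N(u)\big)\Big]dt. \tag{3.5}
$$
Stop the process when $\|u\|_{H^1}$ reaches a given level, and let $\delta\to0$ by dominated convergence. ∎

Note that (3.5) uses the regularity of $G$, $\mathcal DG$ and $\mathcal D^2G$ only on $H^2$.

Our correctors are averages along the free flow. The next lemma bounds the effect of the nonlinearity on such averages. For $\Lambda\ge1$ define
$$
w_\Lambda(s)=\Lambda^2\min\big(|\Lambda^2s|^{-1/2},|\Lambda^2s|^{-3}\big),\qquad
Q_\Lambda(\varphi)=\int_{\mathbb R}w_\Lambda(s)\|U(s)\varphi\|_r^r\,ds .
$$
The weight satisfies
$$
\int_{\mathbb R}w_\Lambda\,ds=5,\qquad \int_0^\infty s\,w_\Lambda\,ds=\tfrac53\Lambda^{-2}. \tag{3.6}
$$

**Lemma 3.3.** *Let $k\in L^\infty(\mathbb R;\mathbb R)$, let $\Theta(z)$ be either $|z|^r$ or $F(|z|^2)$, and set*
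$$
G(\varphi)=\int_{\mathbb R}k(s)\int_{\mathbb R^d}\Theta(U(s)\varphi)\,dx\,ds .
$$
*Then $G\in C^1(H^1)$, and its gradient is a continuous map $H^1\to L^2$ that is bounded on bounded sets. If $\|\varphi\|_2\le\|u_0\|_2$ and $\|\nabla\varphi\|_2\le\Lambda$, then*
$$
|G(\varphi)|\le C\|k\|_\infty\Lambda,\qquad
\big|G'(\varphi)\big(iN(\varphi)\big)\big|\le C\|k\|_\infty\,\Lambda\,\big(1+\|\varphi\|_r^r+Q_\Lambda(\varphi)\big). \tag{3.7}
$$

*Proof.* Put $p(s)=\|U(s)\varphi\|_r$. By (3.1),
$$
\sup_sp(s)\le C\Lambda^{3/r},\qquad \int_{\mathbb R}p^m\,ds\le C\Lambda^{3m/r-2}\quad\text{for } m\ge q. \tag{3.8}
$$
The case $m=r$ gives the first bound in (3.7).

The linear map $\varphi\mapsto U(\cdot)\varphi$ is bounded from $H^1$ into $L^m(\mathbb R;L^r)$ for $q\le m\le\infty$. Hence $G$ is $C^1$, with
$$
G'(\varphi)h=\int k(s)\big(\nabla\Theta(U(s)\varphi),U(s)h\big)\,ds,\qquad
|G'(\varphi)h|\le C\|k\|_\infty\int p(s)^{r-1}\|U(s)h\|_r\,ds .
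$$
Strichartz's inequality and (3.8) with $m=(r-1)q'\ge q$ give
$$
|G'(\varphi)h|\le C\|k\|_\infty\|p^{r-1}\|_{L^{q'}}\|h\|_2\le C\|k\|_\infty\Lambda\|h\|_2 . \tag{3.9}
$$
So the formula for $G'(\varphi)h$ extends to $h\in L^2$. The gradient is continuous because composition with $\nabla\Theta$ is continuous from $L^{(r-1)q'}L^r$ to $L^{q'}L^{r'}$.

Estimate (3.9) takes care of $h=iN_1(\varphi)$. For $h=iN_2(\varphi)$, the dispersive inequality gives
$$
\big|G'(\varphi)\big(iN_2(\varphi)\big)\big|\le C\|k\|_\infty\,p(0)^{r-1}M,\qquad M=\int|s|^{-3/r}p(s)^{r-1}\,ds .
$$
We claim that $M\le C\Lambda\,Q_\Lambda(\varphi)^{1/r}$. By Hölder's inequality,
$$
M\le Q_\Lambda(\varphi)^{1/r}\,\big\||s|^{-3/r}w_\Lambda^{-1/r}p^{r-2}\big\|_{L^{r'}},
\qquad
|s|^{-3/r}w_\Lambda^{-1/r}=\Lambda^{4/r}\max\big(|\Lambda^2s|^{-5/(2r)},1\big).
$$

On $|s|\le\Lambda^{-2}$ we use the first bound in (3.8) and $\frac{5r'}{2r}=\frac5{2(r-1)}<1$. On $|s|\ge\Lambda^{-2}$ we use the second bound with $m=(r-2)r'$, which is at least $q$ because $r\ge4$. In both regions the $L^{r'}$ norm is at most
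$$
C\Lambda^{\frac4r+\frac{3(r-2)}r-\frac2{r'}}=C\Lambda .
$$
This proves the claim. Finally, $p(0)^{r-1}Q_\Lambda^{1/r}\le p(0)^r+Q_\Lambda$ by Young's inequality. ∎

## 4. A priori estimates between stopping times

In this section $\Lambda\ge1$ and $0<T\le1$ are constants, and $\tau\le\tau'$ are bounded stopping times such that, almost surely,
$$
\tau'<\tau^*,\qquad \tau'\le\tau+T,\qquad \sup_{t\le\tau'}\|\nabla u(t)\|_2\le\Lambda. \tag{4.1}
$$
We write $\mathbb E_\tau=\mathbb E[\,\cdot\mid\mathcal F_\tau]$. The stochastic integrals below have bounded integrands on $[\tau,\tau']$, so their conditional expectations vanish.

### 4.1. Estimates on the density

The Gagliardo–Nirenberg inequality allows $\|u\|_r^r$ to be of size $\Lambda^3$. Its time average is much smaller.

**Proposition 4.1.** *Under (4.1),*
$$
\mathbb E_\tau\int_\tau^{\tau'}\|u\|_r^r\,dt\le C\Lambda\sqrt T .
$$

*Proof.* For $R>0$ let
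$$
a_R(x)=\int_0^R\big(1-e^{-|x|^2/\lambda^2}\big)\,d\lambda=\sqrt\pi\,|x|-b_R(x),\qquad
b_R(x)=\int_R^\infty\big(1-e^{-|x|^2/\lambda^2}\big)\,d\lambda .
$$
Then $0\le a_R\le R$ and $|D^2b_R|\le C/R$. Take $a=e^{\delta\Delta}a_R$ with $\delta>0$. This function is even, and it is bounded together with all its derivatives. With $\rho=|\varphi|^2$, define
$$
I(\varphi)=\iint a(x-y)\rho(x)\rho(y)\,dx\,dy .
$$
Its gradient is $4(a*\rho)\varphi$, a real multiple of $\varphi$ at each point. Therefore
$$
I'(\varphi)\big(iN(\varphi)\big)=0. \tag{4.2}
$$

For Schwartz $\varphi$, apply the virial identity to the free evolution of $\varphi(x)\varphi(y)$ on $\mathbb R^{2d}$. With $\Xi=\nabla\varphi(x)\varphi(y)-\varphi(x)\nabla\varphi(y)$, it gives
$$
\mathcal DI=4\iint\nabla a(x-y)\cdot\operatorname{Im}(\bar\varphi\nabla\varphi)(x)\,\rho(y)\,dx\,dy,
$$
$$
\mathcal D^2I=4\iint\sum_{j,l}\partial_{jl}a(x-y)\,\Xi_j\overline{\Xi_l}\,dx\,dy+4\iint\Delta a(x-y)\,\nabla\rho(x)\cdot\nabla\rho(y)\,dx\,dy .
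$$
Both $\|\Xi\|_{L^2(\mathbb R^{2d})}$ and $\|\nabla\rho\|_1$ are at most $2\|\varphi\|_2\|\nabla\varphi\|_2$. The formulas therefore extend to $H^1$ by density, and $I$ is admissible.

The function $e^{\delta\Delta}|x|$ is convex, and the Fourier transform of its Laplacian is a positive multiple of $|\xi|^{1-d}e^{-\delta|\xi|^2}$. Using the bound on $D^2b_R$ for the remaining part of $a$, we obtain, for $t\le\tau'$,
$$
\mathcal D^2I(u)\ge c\int e^{-\delta|\xi|^2}|\xi|^{3-d}|\hat\rho(t,\xi)|^2\,d\xi-\frac{C\Lambda^2}R,\qquad c>0 .
$$
By Lemma 3.2, (4.2) and $0\le I\le CR$,
$$
\mathbb E_\tau\int_\tau^{\tau'}\mathcal D^2I(u)\,dt=2\,\mathbb E_\tau\big[I(u(\tau'))-I(u(\tau))\big]\le CR .
$$
Choose $R=\Lambda\sqrt T$ and let $\delta\to0$ by monotone convergence. This gives
$$
\mathbb E_\tau\int_\tau^{\tau'}\|\rho\|_{\dot H^{(3-d)/2}}^2\,dt\le C\Lambda\sqrt T .
$$

It remains to check that $\int\rho^{r/2}\le C\|\rho\|^2_{\dot H^{(3-d)/2}}$.

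- For $d=3$ the two sides agree up to a constant.
- For $d=2$, use $\int\rho^{5/2}\le\|\rho\|_1^{1/2}\|\rho\|_4^2$ and $\dot H^{1/2}\subset L^4$.
- For $d=1$, use $\int\rho^4\le\|\rho\|_1\|\rho\|_\infty^3$ and $\|\rho\|_\infty^{3/2}\le\frac32\|\rho\|_1^{1/2}\|\rho_x\|_2$. ∎

**Remark 4.1.** In the deterministic Morawetz argument the nonlinearity contributes a term that has the wrong sign in the focusing case. Here that term is absent, by (4.2). This is the rigorous form of the fact that $\mathcal H_0$ does not appear in the density equation of (2.1).

The bound (3.7) also involves $Q_\Lambda$, which is not a functional of the density. We compare it with $\|u\|_r^r$ by means of a first corrector.

**Lemma 4.2.** *There is a constant $\Lambda_0$ such that, under (4.1) with $\Lambda\ge\Lambda_0$,*
$$
\mathbb E_\tau\int_\tau^{\tau'}Q_\Lambda(u)\,dt\le C\big(\Lambda\sqrt T+1\big).
$$

*Proof.* Set
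$$
K(s)=\int_{|s|}^\infty(s'-|s|)\,w_\Lambda(s')\,ds',\qquad
\Psi(\varphi)=\int K(s)\|U(s)\varphi\|_r^r\,ds .
$$
By (3.6), we have $0\le K\le\frac53\Lambda^{-2}$, $|K'|\le\frac52$, and $K''=w_\Lambda-5\delta_0$ in the sense of distributions.

With $p$ as in Lemma 3.3, $\Psi(U(s)\varphi)=(K*p^r)(s)$. Moreover, $\varphi\mapsto p^r$ is continuous from $H^1$ to $L^1(\mathbb R)\cap C_b(\mathbb R)$ and bounded on bounded sets. Together with Lemma 3.3, this shows that $\Psi$ is admissible and
$$
\mathcal D^2\Psi(\varphi)=Q_\Lambda(\varphi)-5\|\varphi\|_r^r .
$$
Apply Lemma 3.2 to $\Psi$ and use (3.7) with $k=K$. We find
$$
\frac12\,\mathbb E_\tau\int_\tau^{\tau'}Q_\Lambda(u)\,dt
\le\frac C\Lambda+\frac52\,\mathbb E_\tau\int_\tau^{\tau'}\|u\|_r^r\,dt
+\frac C\Lambda\,\mathbb E_\tau\int_\tau^{\tau'}\big(1+\|u\|_r^r+Q_\Lambda(u)\big)\,dt .
$$
The left side is finite, since $Q_\Lambda(u)\le C\Lambda^3$. For large $\Lambda$ it absorbs the last $Q_\Lambda$ term, and Proposition 4.1 finishes the proof. ∎

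### 4.2. Estimate on the kinetic energy

Define
$$
\mathcal H_1(\varphi)=\|\nabla\varphi\|_2^2,\qquad P(\varphi)=\int F(|\varphi|^2)\,dx,\qquad
\Phi(\varphi)=\int_0^\infty P(U(s)\varphi)\,ds .
$$
The corrector $\Phi$ is covered by Lemma 3.3 with $k=\mathbf 1_{(0,\infty)}$, and it solves $\mathcal D\Phi=-P$.

**Lemma 4.3.** *For $t<\tau^*$,*
$$
d(\mathcal H_1+2\Phi)(u)=-2P(u)\,dW_t+\Big[2\Phi'(u)\big(iN(u)\big)-2\big(i\nabla u,\nabla N_1(u)\big)\Big]dt. \tag{4.3}
$$

*Proof.* Let $G=\mathcal H_1+2\Phi$. Since $\mathcal D\mathcal H_1=0$, for $\varphi\in H^2$ we have
$$
\mathcal DG=-2P,\qquad
\tfrac12\mathcal D^2G=-\mathcal DP=-2\big(N_2(\varphi),i\Delta\varphi\big)=2\big(i\nabla\varphi,\nabla N_2(\varphi)\big).
$$
These functionals are continuous on $H^2$, so (3.5) applies to $G$. Its drift is
$$
2\big(i\nabla u^\delta,\nabla N_2(u^\delta)\big)-2\big(i\nabla u^{2\delta},\nabla N_2(u)\big)
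-2\big(i\nabla u^{2\delta},\nabla N_1(u)\big)+2\Phi'(u^\delta)\big(ie^{\delta\Delta}N(u)\big).
$$

By Proposition 3.1(i), for almost every $t$ we have $u^\delta\to u$ in $W^{1,r}$. For such $t$, (3.2) gives $\nabla N_2(u^\delta)\to\nabla N_2(u)$ in $L^{r'}$, so the first two terms cancel in the limit. They are dominated by $C\|u\|_r^{r-2}\|\nabla u\|_r^2$, which is locally integrable in time because $q>2$.

After stopping as in Lemma 3.2, the last two terms and the integrand $P(u^\delta)$ converge boundedly. So does $G(u^\delta)$. Letting $\delta\to0$ proves (4.3). ∎

**Proposition 4.4.** *Under (4.1) with $\Lambda\ge\Lambda_0$,*
$$
\mathbb E_\tau\big|\mathcal H_1(u(\tau'))-\mathcal H_1(u(\tau))\big|\le C\big(\Lambda+\Lambda^2T^{1/4}\big).
$$

*Proof.* Integrate (4.3) from $\tau$ to $\tau'$. The boundary values of $\Phi$ are bounded by $C\Lambda$, by (3.7). The term with $N_1$ contributes at most $C\Lambda^2T$.

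For the martingale, (3.1) and (3.2) give $P(u)^2\le C\Lambda^3\|u\|_r^r$. By Itô's isometry and Proposition 4.1,
$$
\mathbb E_\tau\Big|\int_\tau^{\tau'}P(u)\,dW_t\Big|\le C\big(\Lambda^3\cdot\Lambda\sqrt T\big)^{1/2}=C\Lambda^2T^{1/4}.
$$
For the remaining drift, (3.7), Proposition 4.1 and Lemma 4.2 give
$$
\mathbb E_\tau\int_\tau^{\tau'}\big|\Phi'(u)\big(iN(u)\big)\big|\,dt\le C\Lambda\big(1+\Lambda\sqrt T\big).
$$
Since $T\le1$, adding these bounds proves the claim. ∎

## 5. Global existence

We can now prove the main result.

**Theorem 5.1.** *Let $d\in\{1,2,3\}$, let $f$ satisfy (1.2), and let $\gamma\in\mathbb R$ and $\varepsilon\neq0$. For every $u_0\in H^1(\mathbb R^d)$, equation (1.1) has almost surely a unique solution $u\in C([0,\infty);H^1)$. This solution is adapted and conserves the mass. For every $m\ge1$ there is a constant $C$, depending only on $m,d,C_f,\gamma,\varepsilon$ and $\|u_0\|_2$, such that*
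$$
\mathbb E\sup_{0\le t'\le t}\|\nabla u(t')\|_2^m\le Ce^{Ct}\big(1+\|\nabla u_0\|_2\big)^m\qquad\text{for all } t\ge0. \tag{5.1}
$$

*Proof.* By Proposition 3.1, it suffices to prove that $\tau^*=\infty$ almost surely and that (5.1) holds. Assume first that $B=W$. For integers $n$ with $2^n\ge1+\|\nabla u_0\|_2$, let
$$
\tau_n=\inf\{t<\tau^*:\|\nabla u(t)\|_2\ge2^n\},\qquad\inf\emptyset=\infty .
$$
If $\tau^*<\infty$, then $\tau_n<\tau^*$ for all $n$, by Proposition 3.1(iii).

*Step 1: the time needed to double.* Fix $T\in(0,1]$ and $j\in\mathbb N$. The choices
$$
\tau=\tau_n\wedge j,\qquad\tau'=\tau_{n+1}\wedge(\tau+T),\qquad\Lambda=2^{n+1}
$$
satisfy (4.1). On the event $\{\tau_n\le j,\ \tau_{n+1}\le\tau_n+T\}$, the kinetic energy increases by $\frac34\Lambda^2$ between $\tau$ and $\tau'$. Apply Markov's inequality and Proposition 4.4, and let $j\to\infty$. If $2^{n+1}\ge\Lambda_0$, we get
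$$
\mathbb P\big(\tau_{n+1}\le\tau_n+T\mid\mathcal F_{\tau_n}\big)\le C\big(2^{-n}+T^{1/4}\big)\qquad\text{on }\{\tau_n<\infty\}. \tag{5.2}
$$

*Step 2: iteration.* Given $m$, choose $T$ and $n_m$ such that, for $n\ge n_m$, we have $2^{n+1}\ge\Lambda_0$ and the right side of (5.2) is at most $2^{-m-2}$. Then choose $\lambda$ with $e^{-\lambda T}\le2^{-m-2}$. Let $n_0$ be the least integer such that $n_0\ge n_m$ and $2^{n_0}\ge1+\|\nabla u_0\|_2$. For $n\ge n_0$, (5.2) implies
$$
\mathbb E\,e^{-\lambda\tau_{n+1}}\le\big(2^{-m-2}+e^{-\lambda T}\big)\,\mathbb E\,e^{-\lambda\tau_n}\le2^{-m-1}\,\mathbb E\,e^{-\lambda\tau_n}.
$$
Consequently,
$$
\mathbb P(\tau_n\le t)\le e^{\lambda t}\,2^{-(m+1)(n-n_0)} .
$$
Since $\{\tau^*\le t\}\subset\{\tau_n\le t\}$ for every $n$, we conclude that $\tau^*=\infty$ almost surely. Moreover,
$$
\mathbb E\sup_{t'\le t}\|\nabla u(t')\|_2^m\le2^{mn_0}+\sum_{n\ge n_0}2^{m(n+1)}\,\mathbb P(\tau_n\le t)\le C_m\,e^{\lambda t}\,2^{mn_0},
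$$
which is (5.1).

*Step 3: general $\gamma$ and $\varepsilon$.* The dilation $u(x)\mapsto u(|\varepsilon|^{1/2}x)$ and the symmetry $W\mapsto-W$ reduce the problem to $\varepsilon=1$, with the same $f$ and a new $\gamma$. On $[0,t]$, the law of $B$ then has the density $Z=\exp(\gamma W_t-\gamma^2t/2)$ with respect to Wiener measure, and $\mathbb EZ^2=e^{\gamma^2t}$.

Both the event $\{\tau^*>t\}$ and the solution on $[0,t]$ are determined by the path on $[0,t]$. Hence $\tau^*>t$ almost surely. Estimate (5.1) follows from the Cauchy–Schwarz inequality and the case $B=W$ with exponent $2m$. ∎

**Remark 5.1.** Take $d=3$, $\gamma=1$ and $f(\rho)=\rho$. For $\varepsilon=0$, every solution with negative energy and finite variance blows up [15]. By Theorem 5.1, for any $\varepsilon\ne0$ the same datum gives a global solution almost surely. The exceptional null set may depend on the datum.

The theorem also applies to the models from which (1.1) is derived. Let $B^n$ be random continuous paths with $B^n_0=0$ that converge in law to $B$ in $C([0,T])$. An example is
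$$
B^n_t=\gamma t+n\int_0^t\eta(n^2t')\,dt',
$$
where $\eta$ is a centered stationary process obeying a functional central limit theorem with variance $\varepsilon^2$. Convergence results of this kind go back to [11, 16]. Theorem 5.1 gives one on arbitrary time intervals for a supercritical equation.

**Corollary 5.2.** *Let $d=3$, $f(\rho)=\kappa\rho$, $u_0\in H^2$ and $T>0$. Let $u^n$ be the maximal $H^2$ solution of (1.3) with $B^n$ in place of $B$. Then the probability that $u^n$ exists on $[0,T]$ tends to one. If $u^n$ is set equal to zero on the complementary event, then $u^n\to u$ in law in $C([0,T];H^2)$.*

*Proof.* For the cubic nonlinearity we may take $N_1=0$ and $N_2=N$ in the proof of Proposition 3.1. Since $\|\nabla\varphi\|_4^2\le C\|\varphi\|_4\|D^2\varphi\|_4$, we have
$$
\|D^2N(\varphi)\|_{4/3}\le C\|\varphi\|_4^2\,\|D^2\varphi\|_4 .
$$
The fixed point argument therefore propagates $H^2$ regularity on intervals whose length depends only on $\ell_T$ and the $H^1$ norm. By Theorem 5.1, $u\in C([0,T];H^2)$ almost surely.

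For any continuous path $b$, equation (1.3) is equivalent to the ordinary differential equation
$$
\dot v=\mathcal N(b(t),v),\qquad \mathcal N(s,\xi)=iU(-s)N(U(s)\xi),
$$
in the algebra $H^2$. The map $\mathcal N$ is continuous, and it is Lipschitz in $\xi$ on bounded sets, uniformly in $s$.

If $v$ exists on $[0,T]$ and $b_n\to b$ uniformly, then $\mathcal N(b_n,v)\to\mathcal N(b,v)$ uniformly on $[0,T]$, by compactness. Gronwall's inequality then shows that the set of paths for which the solution exists on $[0,T]$ is open, and that the solution depends continuously on the path in this set. The set has full measure under the law of $B$. The portmanteau and continuous mapping theorems complete the proof. ∎

## 6. Conclusion

We have shown that white noise dispersion of any strength prevents blow-up in $H^1(\mathbb R^d)$, $d\le3$, for nonlinearities of either sign up to the exponent $\sigma=3/d$. The proof uses the structure of the equation twice. The nonlinearity does not move the density, which gives a Morawetz estimate. The bracket that drives the kinetic energy is a derivative along the noise, which gives a corrected energy.

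Several questions remain. At $\sigma=3/d$ the bound in Proposition 4.4 has the same order in $\Lambda$ as the kinetic energy itself, so the method stops there. The formal count of Section 2 suggests that in the rest of the range conjectured in [2], $3/d<\sigma<4/d$, the doubling times may shrink, and we do not know whether blow-up can occur. The cases of dimension $d\ge4$ and of fractional Brownian modulation are also left open.
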